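\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Law}{\operatorname{Law}}

\title{Equivalence of Laws for Mixed Fractional Equations\\ with Random and Path-dependent Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when a process driven by a Brownian motion and an independent fractional Brownian motion has the same null sets as the process driven by the rougher noise alone. For constant coefficients, Cheridito and van Zanten showed that this happens exactly when the two Hurst indices differ by more than $1/4$. Their proofs rely on Gaussianity. We show that the threshold is unchanged when the coefficients are random and depend on both noises. The main tool is a Girsanov theorem for drifts of infinite energy, obtained by composing two singular shifts whose divergent energies cancel. For $H>3/4$ we deduce that the solution of a mixed stochastic differential equation is equivalent in law to the underlying It\^o diffusion, with an explicit likelihood. For $1/2<H\le 3/4$ the two laws are singular. For $H<1/4$ we deduce that additive fractional noise gives weak existence and uniqueness in law for every It\^o equation with bounded measurable coefficients, which may be path-dependent and degenerate. Both existence and uniqueness can fail for each $H\ge1/4$.
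\end{abstract}

\noindent\textit{Mathematics Subject Classification 2020:} 60G30, 60G22, 60H10.\\
\textit{Keywords:} Girsanov theorem, Equivalence of measures, Mixed fractional Brownian motion, Likelihood, Uniqueness in law, Regularization by noise.

\section{Introduction}

\subsection{Motivation: from mixed fractional Brownian motion to mixed equations}

Let $B$ be a Brownian motion and $B^H$ an independent fractional Brownian motion (fBm) with Hurst index $H\neq1/2$, both observed on $[0,T]$. The process $B^H$ is not a semimartingale, and its law is singular to that of $B$. \citet{Che01} discovered that the sum $B+B^H$ is nevertheless equivalent in law to $B$ when $H>3/4$. At the other end of the scale, \citet{vZ07} showed that it is equivalent to $B^H$ when $H<1/4$. Both thresholds are sharp. These theorems exclude arbitrage in the mixed Black--Scholes model with $H>3/4$, supply likelihoods for inference \citep{CCK16}, and identify the parameters that cannot be estimated from a finite time window \citep{CDM25}.

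Many models built from the two noises have random coefficients. For $H>1/2$ the basic example is the mixed stochastic differential equation (SDE)
\begin{equation}\label{eq:mixed}
dX_t=b(X_t)\,dt+\sigma(X_t)\,dB_t+\rho(X_t)\,dB^H_t,\qquad X_0=x_0,
\end{equation}
where the last integral is a Young integral. For $H<1/2$ it is an It\^o equation with additive fractional noise,
\begin{equation}\label{eq:additive}
dX_t=b(t,X)\,dt+\sigma(t,X)\,dW_t+dB^H_t,\qquad X_0=x_0,
\end{equation}
where $W$ is a Brownian motion and the coefficients may depend on the past of $X$. Do the thresholds $3/4$ and $1/4$ survive in these models? In particular, is the solution of \eqref{eq:mixed} a semimartingale in its own filtration when $H>3/4$, and does it have a likelihood? As far as we know, these questions have remained open.

The difficulty is that neither classical tool applies. After a linear change of variables, both problems formally concern a white noise $\dot B$ shifted by a drift
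\[
h_t=\int_0^t(t-s)^{\gamma-1}\theta_s\,dW_s,\qquad \gamma=|H-1/2|.
\]
This drift is only a distribution, so its energy $\int|h_t|^2dt$ is infinite and Girsanov's theorem is unavailable. If $\theta$ were independent of the noises, one could condition on it and use the Feldman--H\'ajek theorem. In \eqref{eq:mixed} and \eqref{eq:additive}, however, $\theta$ is a functional of the noises, and the conditional law is not a Gaussian shift.

\subsection{Contributions and literature review}

Our main result, Theorem \ref{thm:girsanov}, is a Girsanov theorem for such drifts. It holds for $\gamma>1/4$ and every bounded predictable $\theta$, with no continuity, non-degeneracy or independence assumption. Theorem \ref{thm:dichotomy} shows that for $\gamma\le1/4$ absolute continuity fails for every non-zero $\theta$. When $\theta$ is a functional of the observed path, we also compute the likelihood and prove uniqueness in law. These results settle the questions above; see Theorems \ref{thm:mixed} and \ref{thm:additive} and Table \ref{tab:lit}.

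\paragraph{Equivalence of laws} Girsanov's theorem and its extension by \citet{KS70} cover adapted drifts of finite energy; \citet{HS23} give a criterion of this type for fBm. The anticipating theory of \citet{Ram74} and \citet{UZ00} also treats shifts with values in the Cameron--Martin space. The results of \citet{Che01}, \citet{BN03}, \citet{vZ07} and \citet{CCK16} go beyond finite energy. Like the underlying criterion of \citet{She66}, they concern Gaussian processes. Our proof shifts $B$ by $W$ and then shifts $W$ by the result. This pair of shears has the form of a leapfrog step, and the log-density is its energy error. The exponent $1/4$ arises from a similar cancellation in the analysis of hybrid Monte Carlo by \citet{BPRSS13}.

\paragraph{Mixed equations} Existence and uniqueness for \eqref{eq:mixed} are due to \citet{Kub02}, \citet{GN08} and \citet{MS11}, and \citet{SS14} study the law at a fixed time. The likelihood formulas of \citet{CCK16} allow a general drift but require additive mixed noise. \citet{CDM25} develop estimators for mixed processes with stochastic volatility, while their non-identifiability statements come from the Gaussian submodel. For \eqref{eq:additive} with $\sigma=0$, regularization by fractional noise goes back to \citet{NO02}. \citet{BH23} prove weak existence for state-dependent $\sigma\in L^p$ and small $H$, but not uniqueness. Without the fractional noise, uniqueness fails even for uniformly elliptic state-dependent $\sigma$ \citep{Nad97}.

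\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|p{4.2cm}|p{4.2cm}|p{4.2cm}|}
\hline
Coefficients & Brownian motion dominates, $H>3/4$ & fBm dominates, $H<1/4$\\ \hline
constant & \citet{Che01}, \citet{CCK16} & \citet{vZ07}, \citet{CCK16}\\ \hline
adapted to both noises & $(*)$ Corollary \ref{cor:young} & $(*)$ Theorem \ref{thm:additive}(i)\\ \hline
functions of the solution & $(*)$ Theorem \ref{thm:mixed} & $(*)$ Theorem \ref{thm:additive}(ii)\\ \hline
\end{tabular}
\caption{Absolute continuity for mixed processes. Entries marked $(*)$ are new.}\label{tab:lit}
\end{table}

\paragraph{Outline of paper} Section \ref{sec:setting} introduces mixed Volterra processes. Section \ref{sec:adapted} constructs the change of measure and proves that the threshold is sharp. Section \ref{sec:feedback} treats kernels that depend on the observed path. Section \ref{sec:appl} applies the results to \eqref{eq:mixed} and \eqref{eq:additive}, and Section \ref{sec:concl} concludes. The longer proofs are in the appendices.

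\section{Mixed Volterra processes}\label{sec:setting}

We work on a filtered space $(\Omega,\F,(\F_t)_{t\le T},\P)$ satisfying the usual conditions. It carries a standard $(\F_t)$-Brownian motion $(B,W)$ in $\R^d\times\R^m$. We write $\W$ and $\W'$ for Wiener measure in dimensions $d$ and $m$, $|\cdot|$ for the Euclidean or Frobenius norm, and $\mathcal E(\cdot)$ for the stochastic exponential at time $T$. Constants hidden in $\lesssim$ depend on $T$, the dimensions and the exponents, and on any bounds that have been fixed in the context.

We use the norm $\|\xi\|_\psi=\sup_{p\ge2}p^{-1/2}\|\xi\|_{L^p}$ and call a process $a$ \emph{sub-Gaussian} if $\sup_t\|a_t\|_\psi<\infty$. Two standard facts are needed.
\begin{itemize}
\item[(F1)] If $f$ is predictable and $\int|f|^2dt\le c^2$ almost surely, then its integral against a Brownian motion has $\psi$-norm $\lesssim c$.
\item[(F2)] If $\sup_t\|a_t\|_\psi\le c$, then $\E\exp(\lambda\int_I|a_t|^2dt)\le2$ for every interval $I$ with $4e\lambda|I|c^2\le1$. This follows from Jensen's inequality and the exponential series. Hence the stochastic exponential of a predictable sub-Gaussian integrand is a martingale \citep[Corollary 3.5.14]{KaSh91}.
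\end{itemize}

\begin{definition}[Mixed Volterra process]
Let $\gamma\in(0,1/2)$. A \emph{kernel of order $\gamma$} is an $\R^{d\times m}$-valued function $k(t,s,\omega)$, $0\le s<t\le T$, which is measurable for the product of the Borel $\sigma$-field in $t$ and the predictable $\sigma$-field in $(s,\omega)$, and which satisfies
\[
[k]_\gamma:=\sup_{t,s,\omega}\,(t-s)^{1-\gamma}|k(t,s,\omega)|<\infty .
\]
We set
\[
\bar k(t,s)=\int_s^tk(u,s)\,du,\qquad Z^k_t=\int_0^t\bar k(t,s)\,dW_s,
\]
and call $B+Z^k$ a \emph{mixed Volterra process}. The \emph{cut-off} of $k$ is $k_n=k\one_{\{t-s>1/n\}}$.
\end{definition}

\begin{remark}\label{rem:basic}
The following properties are used throughout.
\begin{itemize}
\item If $k$ is bounded, stochastic Fubini gives $Z^k_t=\int_0^th_u\,du$, where $h_t=\int_0^tk(t,s)\,dW_s$ is sub-Gaussian.
\item For $\gamma'<\gamma$ we have
\begin{equation}\label{eq:cut}
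[k-k_n]_{\gamma'}\le n^{\gamma'-\gamma}[k]_\gamma .
\end{equation}
\item By scaling, for $\delta>0$,
\begin{equation}\label{eq:beta}
\int_0^\infty x^{\gamma-1}(x+\delta)^{\gamma-1}dx\lesssim\delta^{2\gamma-1}.
\end{equation}
With (F1) this gives $\|Z^k_t-Z^k_s\|_\psi\lesssim[k]_\gamma|t-s|^{1/2+\gamma}$. By Kolmogorov's criterion and \eqref{eq:cut}, $Z^{k_n}\to Z^k$ in probability in every H\"older norm of order less than $1/2+\gamma$.
\end{itemize}
\end{remark}

The positive results rest on the following assumption.

\begin{assumption}\label{ass}
The order satisfies $1/4<\gamma<1/2$. We then fix $\gamma'\in(1/4,\gamma)$.
\end{assumption}

It enters only through the integrability of $x^{4\gamma-2}$ and $x^{2\gamma-3/2}$ near zero.

\section{Adapted kernels: the change of measure}\label{sec:adapted}

\subsection{Shifting both noises}

Let $k$ be a bounded kernel and $Y=B+Z^k$. Girsanov's theorem turns $Y$ into a Brownian motion, but its density degenerates as the bound on $k$ is removed. We therefore follow it by a second shift, which changes $W$ and leaves the law of $Y$ alone. Define
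\[
h_t=\int_0^tk(t,s)\,dW_s,\qquad g_s=\int_s^Tk(t,s)^\top dY_t,\qquad V_t=W_t-\int_0^tg_s\,ds,
\]
and
\[
U(k)=\frac12\int_0^T|g_s|^2ds-\frac12\int_0^T|h_t|^2dt .
\]

\begin{proposition}\label{prop:two}
For a bounded kernel, $e^{-U(k)}\P$ is a probability measure under which $(Y,V)$ has law $\W\otimes\W'$.
\end{proposition}

\begin{proof}
By (F2), $\Q=\mathcal E(-\int h\cdot dB)\,\P$ is a probability measure. Under $\Q$ the pair $(Y,W)$ is an $(\F_t)$-Brownian motion. Hence $W$ is also a Brownian motion for the filtration $\mathcal G_s=\F_s\vee\sigma(Y_t:t\le T)$.

Call a kernel \emph{elementary} if it is a finite sum of terms $\zeta\one_{(s_1,s_2]}(s)\one_{(t_1,t_2]}(t)$, with $s_2\le t_1$ and $\zeta$ bounded and $\F_{s_1}$-measurable. For elementary kernels, $g$ is $(\mathcal G_s)$-predictable and
\begin{equation}\label{eq:swap}
\int_0^Th_t\cdot dY_t=\int_0^Tg_s\cdot dW_s .
\end{equation}
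Keep the Brownian motion $(Y,W)$ fixed. Then $h$, $g$ and both sides of \eqref{eq:swap} depend isometrically on $k\in L^2(dt\,ds\,d\Q)$. Since elementary kernels are dense, both properties hold for our $k$.

The process $g$ is sub-Gaussian under $\Q$. Thus $\hat\P=\mathcal E(\int g\cdot dW)\,\Q$ is a probability measure that agrees with $\Q$ on $\mathcal G_0$. Under $\hat\P$, the process $Y$ is still a Brownian motion, and $V$ is a $(\mathcal G_s)$-Brownian motion, hence independent of $Y$. Finally, by \eqref{eq:swap},
\[
\log\frac{d\hat\P}{d\P}=-\int h\cdot dB-\frac12\int|h|^2dt+\int h\cdot dY-\frac12\int|g|^2ds=-U(k).\qedhere
\]
\end{proof}

\subsection{Removing the cut-off}

Each of the two energies in $U(k_n)$ can diverge like $n^{1-2\gamma}$. The next lemma shows that their difference stays bounded.

\begin{lemma}\label{lem:energy}
For a bounded kernel $k$,
\[
U(k)=\int_0^Ta^B_t\cdot dB_t+\int_0^Ta^W_t\cdot dW_t+\frac12\int_0^T|\eta_t|^2dt ,
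\]
with $a^B$ and $a^W$ predictable. Each of $a^B,a^W,\eta$ is a finite sum of bilinear or trilinear expressions in $k$. For any $\gamma\in(1/4,1/2)$, each such expression, evaluated at bounded kernels $k^i$, has $\psi$-norm $\lesssim\prod_i[k^i]_\gamma$ uniformly in time.
\end{lemma}

\begin{proof}
It\^o's formula produces the same term $\iint|k|^2$ in both energies, and these two terms cancel. See Appendix \ref{app:energy} for the computation and the bounds.
\end{proof}

\begin{theorem}\label{thm:girsanov}
Let $k$ be a kernel of order $\gamma$ satisfying Assumption \ref{ass}. Let $\mu$ be predictable with $\int|\mu|^2dt<\infty$ almost surely and $\E\,\mathcal E(-\int\mu\cdot dB)=1$. Then there is a probability measure $\hat\P\sim\P$ under which
\[
Y_t=B_t+\int_0^t\mu_s\,ds+Z^k_t
\]
has law $\W$. In particular, $\Law(Y)\sim\W$.
\end{theorem}

\begin{proof}
\emph{Reduction to a small kernel.} A classical Girsanov transformation absorbs $\mu$ into $B$, and $W$ remains a Brownian motion. For any $n_0$, a second one absorbs $Z^{k_{n_0}}$, by Remark \ref{rem:basic} and (F2). We may therefore replace $k$ by $k-k_{n_0}$. By \eqref{eq:cut}, we may assume that $\mu=0$ and $[k]_{\gamma'}\le\varepsilon_0$, where $\varepsilon_0$ is a constant chosen below.

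\emph{Passage to the limit.} Let $Y^n=B+Z^{k_n}$ and $U_n=U(k_n)$. By Lemma \ref{lem:energy} with exponent $\gamma'$, multilinearity and \eqref{eq:cut}, $U_n$ converges in $L^2$ to some $U$. For a continuous local martingale $N$ started at zero, the Cauchy--Schwarz inequality gives $\E e^{N_T}\le(\E e^{2\langle N\rangle_T})^{1/2}$. Dropping the non-negative last term of $U_n$, we obtain
\[
\E e^{-2U_n}\le\Big(\E\exp\Big(8\int_0^T\big(|a^B_t|^2+|a^W_t|^2\big)\,dt\Big)\Big)^{1/2},
\]
where $a^B,a^W$ are computed from $k_n$. Their $\psi$-norms are $\lesssim\varepsilon_0^2+\varepsilon_0^3$. By (F2), the right-hand side is at most $\sqrt2$ for all $n$ once $\varepsilon_0$ is small.

It follows that $e^{-U_n}\to e^{-U}$ in $L^1$, so $\hat\P=e^{-U}\P$ is a probability measure equivalent to $\P$. Also $Y^n\to Y$ uniformly in probability. For bounded continuous $\Phi$, Proposition \ref{prop:two} now gives
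\[
\E[\Phi(Y)e^{-U}]=\lim_n\E[\Phi(Y^n)e^{-U_n}]=\int\Phi\,d\W.\qedhere
\]
\end{proof}

\begin{remark}
Under $\hat\P$, the process $Y$ is a Brownian motion in its own filtration only; it need not be an $(\F_t)$-semimartingale. The kernel may depend on the past of $B$ and $W$ in any way, but the orthogonality of $B$ and $W$ is essential. \citet[Theorem 1.1]{CDM25} show that positive correlation destroys equivalence already for constant coefficients.
\end{remark}

\subsection{At and below the threshold}

For $\gamma\le1/4$ the volatility can be read from the path. As in \citet{CDM25}, we use products of neighbouring increments. To reach the critical value $\gamma=1/4$ we also average over scales. For $j\ge1$ put $\delta=T2^{-j}$ and $\Delta_ix=x_{i\delta}-x_{(i-1)\delta}$, and define
\[
S_j(x,y)=\delta^{-2\gamma}\sum_{i=1}^{2^{j-1}}\Delta_{2i-1}x\cdot\Delta_{2i}y,\qquad \bar S_J(x)=\frac1J\sum_{j=1}^JS_j(x,x).
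\]

\begin{proposition}\label{prop:stat}
Let $0<\gamma\le1/4$. Let $\mu,\sigma,\theta$ be predictable, and suppose that $\int|\mu|^2dt$, $\sup_t|\sigma_t|$ and $\sup_t|\theta_t|$ are almost surely finite. If
\[
X_t=x_0+\int_0^t\mu_s\,ds+\int_0^t\sigma_s\,dB_s+\frac1\gamma\int_0^t(t-s)^\gamma\theta_s\,dW_s,
\]
then $\bar S_J(X)\to c_\gamma\int_0^T|\theta_s|^2ds$ in probability, for a constant $c_\gamma>0$.
\end{proposition}

\begin{proof}
See Appendix \ref{app:stat}.
\end{proof}

\begin{theorem}\label{thm:dichotomy}
Let $0<\gamma<1/2$, let $\mu,\theta$ be as in Proposition \ref{prop:stat}, and suppose that $\int|\theta|^2dt>0$ with positive probability. Put
\[
Y_t=B_t+\int_0^t\mu_s\,ds+\int_0^t(t-s)^\gamma\theta_s\,dW_s .
\]
Then $\Law(Y)\ll\W$ if and only if $\gamma>1/4$. If $\gamma\le1/4$ and $\int|\theta|^2dt>0$ almost surely, the two laws are singular.
\end{theorem}

\begin{proof}
Let $\gamma>1/4$. Replace $\theta_t$ by $\theta_t\one_{\{|\theta_t|\le R\}}$ and $\mu_t$ by $\mu_t\one_{\{\int_0^t|\mu|^2\le R\}}$. Theorem \ref{thm:girsanov} applies to the resulting process. This process equals $Y$ on an event whose probability tends to one as $R\to\infty$, so $\Law(Y)\ll\W$.

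Let $\gamma\le1/4$. Choose a subsequence along which both $\bar S_J(Y)$ and $\bar S_J(B)$ converge almost surely. The set of paths with a positive limit along it is $\W$-null, and its mass under $\Law(Y)$ is $\P(\int|\theta|^2dt>0)$.
\end{proof}

\section{Feedback kernels: explicit likelihood and uniqueness}\label{sec:feedback}

We now let the coefficients be functionals of the observed path. A function $f(s,y)$ of time and a continuous path is \emph{non-anticipative} if it is Borel and $f(s,y)=f(s,y_{\cdot\wedge s})$. A \emph{feedback kernel of order $\gamma$} is a Borel function $\kappa(t,s,y)$ which is non-anticipative in $(s,y)$ and satisfies $|\kappa(t,s,y)|\lesssim(t-s)^{\gamma-1}$.

\subsection{Computing the likelihood}

To cover \eqref{eq:mixed}, we make two extensions in this subsection.
\begin{itemize}
\item We allow $s\in(-\infty,t)$. For $s\le0$ the kernel is deterministic, and $W$ is extended to negative times by an $\F_0$-measurable Brownian motion.
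\item We multiply the drift by a bounded predictable $\R^{d\times l}$-valued functional $\alpha_t(y)$ on Wiener space, and take $\kappa$ with values in $\R^{l\times m}$.
\end{itemize}
Let $y$ be the canonical process under $\W$, and set
\[
c(t,u)=\int_{-\infty}^{t\wedge u}\kappa(t,s,y)\kappa(u,s,y)^\top ds,\qquad \Gamma(t,u)=\alpha_t\,c(t,u)\,\alpha_u^\top .
\]
By \eqref{eq:beta}, $|c(t,u)|\lesssim|t-u|^{2\gamma-1}$, which is square-integrable under Assumption \ref{ass}. The kernel $\Gamma$ therefore defines a non-negative Hilbert--Schmidt operator $\Gamma_t$ on $L^2([0,t];\R^d)$. Since $c(u,r)$ is known at time $u\wedge r$, we can define
\begin{align}
\chi_t(u)&=\alpha_u\int_0^tc(u,r)\,\alpha_r^\top dy_r,\qquad 0\le u\le t,\notag\\
\phi_t&=\chi_t(t)-\int_0^t\Gamma(t,u)\big[(I+\Gamma_t)^{-1}\chi_t\big](u)\,du,\label{eq:phi}\\
\Lambda&=\exp\Big(\int_0^T\phi_t\cdot dy_t-\frac12\int_0^T|\phi_t|^2dt\Big).\label{eq:Lambda}
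\end{align}

\begin{proposition}\label{prop:lik}
Under Assumption \ref{ass}, $\Lambda\W$ is a probability measure equivalent to $\W$. Suppose that $Y^n$ are continuous adapted processes satisfying
\[
Y^n_t=B_t+\int_0^th^n_u\,du,\qquad h^n_t=\alpha_t(Y^n)\int_{-\infty}^t\kappa_n(t,s,Y^n)\,dW_s .
\]
Then $\Law(Y^n)\to\Lambda\W$ in total variation.
\end{proposition}

\begin{proof}
For fixed $n$ this is a conditionally Gaussian filtering problem in the sense of \citet{LS01}. The filtered drift is \eqref{eq:phi} with $\kappa_n$ in place of $\kappa$, and it converges although $h^n$ does not. See Appendix \ref{app:lik}.
\end{proof}

For deterministic $\alpha$ and $\kappa$, the drift $\phi_t$ is a linear functional of $y$, as in the Gaussian formulas of \citet{CCK16}.

\subsection{Existence and uniqueness}

We return to kernels with $s\ge0$ and consider the equation
\begin{equation}\label{eq:feedback}
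Y_t=B_t+\int_0^t\mu(s,Y)\,ds+\int_0^t\bar\kappa(t,s,Y)\,dW_s .
\end{equation}
A \emph{weak solution} is a continuous adapted process $Y$ satisfying \eqref{eq:feedback} on some filtered space that carries a Brownian motion $(B,W)$.

\begin{theorem}\label{thm:feedback}
Let $\kappa$ be a feedback kernel satisfying Assumption \ref{ass}, and let $\mu$ be bounded and non-anticipative. Then \eqref{eq:feedback} has a weak solution, the law of $(Y,B,W)$ is unique, and $\Law(Y)\sim\W$. If $\mu=0$, then $\Law(Y)=\Lambda\W$, with $\Lambda$ given by \eqref{eq:Lambda} for $\alpha=I$.
\end{theorem}

\begin{proof}
Existence follows from Proposition \ref{prop:lik}, because convergence in total variation allows a passage to the limit in measurable coefficients. For uniqueness, we show that under the measure $\hat\P$ of Theorem \ref{thm:girsanov}, $W$ is the sum of a fixed functional of $Y$ and an independent Brownian motion. See Appendix \ref{app:feedback}.
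\end{proof}

\section{Applications: the thresholds $3/4$ and $1/4$}\label{sec:appl}

\subsection{Mixed stochastic differential equations}\label{sec:mixed}

Let $H>1/2$ and $\gamma=H-1/2$. We realize the $m$-dimensional fBm by the Mandelbrot--van Ness formula
\[
B^H_t=\int_{-\infty}^t\int_{s\vee0}^tK(u-s)\,du\,dW_s,\qquad K(x)=a_Hx^{\gamma-1},
\]
where $a_H>0$ is the normalizing constant. The first step reduces a Young integral to a mixed Volterra form. It is a causal version of the paraproduct decomposition of \citet{Bon81}.

\begin{lemma}\label{lem:young}
Let $\rho$ be an adapted $\R^{d\times m}$-valued process whose paths are H\"older continuous of order $\beta>1-H$. There is a predictable $r$ with $\int|r|^2dt<\infty$ almost surely such that
\[
\int_0^t\rho_s\,dB^H_s=\int_0^tr_s\,ds+\frac{a_H}\gamma\int_0^t(t-s)^\gamma\rho_s\,dW_s .
\]
\end{lemma}

\begin{proof}
See Appendix \ref{app:young}.
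\end{proof}

Combining this with Theorem \ref{thm:dichotomy} gives the following result, in which $\rho$ need not be observable.

\begin{corollary}\label{cor:young}
Let $\rho$ be as in Lemma \ref{lem:young}, and not almost surely identically zero. The law of $B+\int\rho\,dB^H$ is absolutely continuous with respect to $\W$ if and only if $H>3/4$. In that case the process is a semimartingale in its own filtration.
\end{corollary}

For \eqref{eq:mixed} in $\R^d$, assume that $b$ and $\sigma$ are Lipschitz and that $\rho$ has a bounded Lipschitz derivative. By \citet[Theorem 2.2 and Section 4]{GN08}, the equation then has a strong solution $X$ whose paths are H\"older continuous of every order less than $1/2$. Let $\Psi$ be the solution map of the It\^o equation $dx=b(x)\,dt+\sigma(x)\,dy$ started at $x_0$, and let $\P^0=\W\circ\Psi^{-1}$ be the law of this diffusion.

\begin{theorem}\label{thm:mixed}
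Under these conditions the following hold.
\begin{itemize}
\item[(i)] Let $H>3/4$ and $\rho=\sigma\alpha$ for a bounded Borel function $\alpha$. Then $\Law(X)\sim\P^0$. More precisely, $\Law(X)=(\Lambda\W)\circ\Psi^{-1}$, where $\Lambda$ is given by \eqref{eq:Lambda} with
\[
\alpha_t=\alpha(\Psi_t(y)),\qquad c(t,u)=H(2H-1)|t-u|^{2H-2}I_m .
\]
\item[(ii)] Let $1/2<H\le3/4$ and $\rho(x_0)\ne0$. Then $\Law(X)$ and $\P^0$ are singular.
\end{itemize}
\end{theorem}

\begin{proof}
For (ii), Lemma \ref{lem:young} applies to $\rho(X)$. By Proposition \ref{prop:stat}, $\bar S_J(X)$ converges in probability to $c_\gamma a_H^2\int|\rho(X_s)|^2ds>0$, whereas $\bar S_J\to0$ under $\P^0$. Passing to a subsequence gives singularity. For (i), we cut off the kernel $K$, apply Proposition \ref{prop:lik}, and show that the resulting solutions converge to $X$. See Appendix \ref{app:mixed}.
\end{proof}

\begin{remark}
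Part (i) does not require ellipticity, only that the fractional noise act in the range of $\sigma$. If $\sigma$ is invertible, the likelihood $d\Law(X)/d\P^0$ is \eqref{eq:Lambda} evaluated at $dy=\sigma(X)^{-1}(dX-b(X)\,dt)$. In the setting of (i), $X$ is a semimartingale in its own filtration. On path space it has the same equivalent local martingale measures as the diffusion, and it shares every almost sure path property of the diffusion.
\end{remark}

\subsection{It\^o equations with additive fractional noise}

Let $H<1/2$ and $\gamma=1/2-H$. For continuous paths starting at zero, define
\[
\mathsf J_ax(t)=t^ax_t-a\int_0^ts^{a-1}x_s\,ds,\qquad \mathsf Ix(t)=\int_0^t(t-s)^{\gamma-1}x_s\,ds,\qquad \mathcal T=b_H\,\mathsf J_{-\gamma}\,\mathsf I\,\mathsf J_\gamma .
\]
For a suitable constant $b_H>0$, the process $\mathcal TB^H$ is a standard Brownian motion \citep[Section 3]{NVV99}. As usual, compatibility of $B^H$ and $W$ with the filtration means that $(\mathcal TB^H,W)$ is an $(\F_t)$-Brownian motion. This is the convention for weak solutions of \eqref{eq:additive} when $H<1/2$. For $H\ge1/2$, which occurs only in the counterexamples, we require only that $W$ be an $(\F_t)$-Brownian motion and $B^H$ an adapted fBm independent of $W$.

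\begin{theorem}\label{thm:additive}
\begin{itemize}
\item[(i)] Let $H<1/2$. Let $\theta$ be predictable, with $\sup_t|\theta_t|<\infty$ almost surely and $\P(\int|\theta|^2dt>0)>0$. Then $\Law(B^H+\int\theta\,dW)\ll\Law(B^H)$ if and only if $H<1/4$. If $H<1/4$ and $\theta$ is bounded, the laws are equivalent.
\item[(ii)] Let $H<1/4$, and let $b$ and $\sigma$ be bounded and non-anticipative. Then \eqref{eq:additive} has a weak solution, its law is unique, and this law is equivalent to that of $x_0+B^H$.
\item[(iii)] Let $H\ge1/4$, $d=m=1$, $b=0$ and $x_0=0$. There is a non-anticipative $\sigma$ with values in $\{0,1\}$ for which \eqref{eq:additive} has two solutions with different laws. There is another for which it has no weak solution.
\end{itemize}
\end{theorem}

\begin{proof}
The operator $\mathcal T$ turns \eqref{eq:additive} into \eqref{eq:feedback}, so that Theorems \ref{thm:girsanov}, \ref{thm:dichotomy} and \ref{thm:feedback} apply. The counterexamples use an event that is determined by the germ of the path at time zero. See Appendix \ref{app:additive}.
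\end{proof}

\section{Conclusions and Outlook}\label{sec:concl}

The gap of $1/4$ in the theorems of Cheridito and van Zanten does not depend on Gaussianity. Above it, the smoother noise can be removed by an equivalent change of measure for any bounded adapted volatility. At or below it, the integrated volatility is a function of the path. This gives the likelihood of mixed SDEs for $H>3/4$. It also gives the exact range of $H$ in which additive fractional noise makes every bounded path-dependent It\^o equation weakly well posed.

Several questions remain. Our volatilities have bounded paths, and scaling suggests that $\theta\in L^{1/\gamma}([0,T])$ should suffice for absolute continuity; we have not proved this. We have not considered jumps, or strong solutions of \eqref{eq:additive}. Finally, \eqref{eq:Lambda} makes maximum likelihood estimation possible for mixed SDEs with state-dependent noise, and its long-time and discrete-time properties remain to be studied.

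\appendix

\section{Adapted kernels: proofs}

\subsection{Proof of Lemma \ref{lem:energy}}\label{app:energy}

Since $k$ is bounded, all integrands below have bounded moments of every order, and stochastic Fubini applies. For $s<r$ define
\[
R(r,s)=\int_0^sk(r,x)k(s,x)^\top dx,\qquad D(s,r)=\int_r^Tk(t,s)^\top k(t,r)\,dt .
\]
Then $R(r,s)$ is predictable in $s$, and $D(s,r)$ is predictable in $r$. For $s\le t$ put
\begin{align*}
h_t(s)&=\int_0^sk(t,r)\,dW_r, & \xi_s(t)&=\int_s^tk(r,s)^\top dB_r, & u_t(s)&=\int_0^sR(t,r)\,dB_r,\\
v_s&=\int_s^Tk(t,s)^\top h_t(s)\,dt, & w_s(t)&=\int_s^tD(s,r)\,dW_r. &&
\end{align*}
Because $k(t,s)$ is $\F_s$-measurable, it can be moved inside stochastic integrals over times after $s$. This gives
\begin{equation}\label{eq:kxi}
\int_0^rk(t,s)\,\xi_s(r)\,ds=u_t(r),\qquad r\le t .
\end{equation}
It also gives $g_s=\xi_s(T)+\eta_s$, where
\[
\eta_s=\int_s^Tk(t,s)^\top h_t\,dt=v_s+w_s(T).
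\]

\emph{The identity.} Apply It\^o's formula to $t\mapsto|\xi_s(t)|^2$ and to $s\mapsto|h_t(s)|^2$, and integrate over the remaining variable. Using \eqref{eq:kxi}, we obtain
\begin{align*}
\int_0^T|\xi_s(T)|^2ds&=2\int_0^Tu_t(t)\cdot dB_t+\iint_{s<t}|k(t,s)|^2\,ds\,dt,\\
\int_0^T|h_t|^2dt&=2\int_0^Tv_s\cdot dW_s+\iint_{s<t}|k(t,s)|^2\,ds\,dt .
\end{align*}
For fixed $s$, the martingales $\xi_s(t)$ and $v_s+w_s(t)$, $t\in[s,T]$, have zero covariation, since $B$ and $W$ are orthogonal. The product rule gives
\[
\int_0^T\xi_s(T)\cdot\eta_s\,ds=\int_0^Tp_t\cdot dB_t+\int_0^Tq_r\cdot dW_r ,
\]
where
\[
p_t=\int_0^tk(t,s)\big(v_s+w_s(t)\big)\,ds,\qquad
q_r=\int_0^rD(s,r)^\top\xi_s(r)\,ds=\int_r^Tk(t,r)^\top u_t(r)\,dt .
\]
The last equality again uses \eqref{eq:kxi}. Expanding $|g_s|^2=|\xi_s(T)+\eta_s|^2$ now yields the stated formula, with
\[
a^B_t=u_t(t)+p_t,\qquad a^W_t=q_t-v_t .
\]

\emph{The bounds.} Write $A=[k]_\gamma$. By \eqref{eq:beta}, both $|R(r,s)|$ and $|D(s,r)|$ are $\lesssim A^2(r-s)^{2\gamma-1}$. Since $4\gamma-2>-1$, (F1) gives
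\[
\|u_t(s)\|_\psi+\|w_s(t)\|_\psi\lesssim A^2 .
\]
By (F1) also, $\|h_t(s)\|_\psi\lesssim A(t-s)^{\gamma-1/2}$. Minkowski's inequality then gives
\[
\|v_s\|_\psi\lesssim A^2\int_s^T(t-s)^{2\gamma-3/2}dt\lesssim A^2 .
\]
Since $x^{\gamma-1}$ is integrable near zero, Minkowski's inequality and the second formula for $q$ give $\|p_t\|_\psi+\|q_t\|_\psi\lesssim A^3$. Each occurrence of $k$ in $u,v,w,p,q$ has been estimated by its own pointwise bound. The same estimates therefore hold when the occurrences are different kernels. \qed

\subsection{Proof of Proposition \ref{prop:stat}}\label{app:stat}

By truncation, we may assume that $\sigma$, $\theta$ and $\int|\mu|^2dt$ are bounded. Write $X=x_0+A+N+Z$ for the terms in the statement, and let $M=\int\theta\,dW$. With $I_i=((i-1)\delta,i\delta]$,
\[
\Delta_iN=\int\one_{I_i}\,dN,\qquad \Delta_iZ=\int f_i\,dM,\qquad f_i(s)=\int_{I_i}(t-s)_+^{\gamma-1}dt .
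\]
By \eqref{eq:beta},
\begin{equation}\label{eq:gram}
0\le\langle f_i,f_l\rangle_{L^2}\lesssim\delta^{1+2\gamma}(1+|i-l|)^{2\gamma-1}.
\end{equation}

\emph{Terms containing $A$.} We have
\[
\sum_i|\Delta_iA|^2\le\delta\int|\mu|^2dt,\qquad \E\sum_i|\Delta_iN|^2\lesssim1,\qquad \E\sum_i|\Delta_iZ|^2\lesssim\delta^{2\gamma}.
\]
By Cauchy--Schwarz, $S_j(A,A)$, $S_j(A,Z)$ and $S_j(Z,A)$ tend to zero in $L^1$. Also, since $\gamma\le1/4$,
\[
\E|S_j(A,N)|+\E|S_j(N,A)|\lesssim\|\mu\|_{L^2(dt\,d\P)}
\]
uniformly in $j$. Suppose that $\mu$ is a bounded predictable step process on a dyadic grid. For large $j$ these two quantities are then sums of martingale differences, with variance $O(\delta^{2-4\gamma})$. By density, they tend to zero in $L^1$ for every $\mu$.

\emph{The other terms.} Let $M',M''\in\{N,M\}$, and let $F(s,t)=\sum_i\varphi_i(s)\varphi'_i(t)$ be a finite sum of products of bounded deterministic functions. By the product rule,
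\[
\sum_i\int\varphi_i\,dM'\cdot\int\varphi_i'\,dM''=\int_0^TF(s,s)\,d\operatorname{tr}\langle M',M''\rangle_s+\mathcal R .
\]
Here $\mathcal R$ is a sum of two iterated integrals. The brackets have bounded densities, so $\E\mathcal R^2\lesssim\|F\|^2_{L^2([0,T]^2)}$. We apply this three times.
\begin{itemize}
\item For $S_j(N,Z)$ and $S_j(Z,N)$ the bracket term vanishes. By \eqref{eq:gram} and the disjointness of the $I_i$, we have $\|F\|^2\lesssim\delta^{1-2\gamma}\to0$.

\item For $J^{-1}\sum_{j\le J}S_j(N,N)$ we have $F=J^{-1}\sum_{j\le J}(T2^{-j})^{-2\gamma}\one_{E_j}$, where $E_j=\bigcup_iI_{2i-1}\times I_{2i}$ at level $j$. The sets $E_j$ are disjoint, miss the diagonal, and have area $\lesssim2^{-j}$. So the bracket term vanishes and
\[
\|F\|^2\lesssim J^{-2}\sum_{j\le J}2^{-j(1-4\gamma)}\le1/J .
\]

\item For $S_j(Z,Z)$ we have $F(s,t)=\delta^{-2\gamma}\sum_if_{2i-1}(s)f_{2i}(t)$. By \eqref{eq:gram},
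\[
\|F\|^2\lesssim\delta^2\sum_{i,l\le2^j}(1+|i-l|)^{4\gamma-2}\lesssim j2^{-j}\to0 .
\]
\end{itemize}

It remains to find the limit of $\int F(s,s)|\theta_s|^2ds$ in the last case. Put $f(x)=(x_+^\gamma-(x-1)_+^\gamma)/\gamma$ and $G(x)=f(x-1)f(x)$. Then $f_i(s)=\delta^\gamma f(i-s/\delta)$, so
\[
F(s,s)=\sum_{i=1}^{2^{j-1}}G(2i-s/\delta).
\]
The function $G$ vanishes for $x\le1$ and satisfies $0\le G(x)\lesssim(1+|x|)^{2\gamma-2}$. Thus $F(s,s)$ is uniformly bounded. For each $s<T$, it differs by $o(1)$ from the $2\delta$-periodic function obtained by summing over all $i\in\mathbb Z$. The latter converges weakly in $L^2$ to its mean $c_\gamma=\frac12\int G>0$. Hence the bracket term converges almost surely to $c_\gamma\int|\theta_s|^2ds$. It is bounded, so the convergence also holds in $L^1$. Averaging over $j$ completes the proof. \qed

\section{Feedback kernels: proofs}

\subsection{Proof of Proposition \ref{prop:lik}}\label{app:lik}

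Let $c^n,\Gamma^n,\chi^n,\phi^n,\Lambda^n$ be the objects built from $\kappa_n$.

\emph{Step 1: $\Law(Y^n)=\Lambda^n\W$.} Fix $n$ and write $Y=Y^n$ and $h=h^n$. The process $h$ is sub-Gaussian, so $\Q=\mathcal E(-\int h\cdot dB)\P$ is a probability measure. Under $\Q$, the process $Y$ is a Brownian motion independent of the two-sided $W$. The density process of $\P$ with respect to $\Q$ satisfies
\[
L_t=1+\int_0^tL_uh_u\cdot dY_u .
\]
We have $\E_\Q[L_T\log L_T]=\frac12\E\int|h|^2dt<\infty$. By the inequalities of Doob and Davis, $\E_\Q(\int|Lh|^2dt)^{1/2}<\infty$. We may therefore integrate out $W$ under the stochastic integral: this is clear for step integrands, and it extends by density in that norm. Thus $\Law(Y)$ has density $\mathcal E(\int m_t(t)\cdot dY_t)$ with respect to $\W$, where
\[
m_t(u)=\frac{\E_\Q[L_th_u\mid Y]}{\E_\Q[L_t\mid Y]},\qquad u\le t .
\]

To compute $m_t$, fix $t$ and put $\xi(s)=\int_{s\vee0}^t\kappa_n(r,s)^\top\alpha_r^\top dY_r$. Expanding $W$ in an orthonormal basis of $L^2(\R;\R^m)$ and using its independence of $Y$, we get $\int_0^th\cdot dY=\int\xi\cdot dW$. Hence
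\[
L_t=\exp\Big(\int\xi\cdot dW-\frac12\int_0^t|h_r|^2dr\Big).
\]
Given $Y$, the function $\xi$ is deterministic and $h$ is a centred Gaussian process with covariance $\Gamma^n$. Gaussian integration by parts gives
\[
m_t(u)=\alpha_u\int\kappa_n(u,s)\,\xi(s)\,ds-\int_0^t\Gamma^n(u,r)\,m_t(r)\,dr .
\]
Since $\kappa_n(u,s)$ is known at time $s$, stochastic Fubini identifies the first term as $\chi^n_t(u)$. So $m_t=(I+\Gamma^n_t)^{-1}\chi^n_t$ in $L^2[0,t]$. Taking $u=t$ in the last display gives $m_t(t)=\phi^n_t$.

\emph{Step 2: convergence.} By \eqref{eq:cut} and \eqref{eq:beta},
\[
|c^n(u,r)-c(u,r)|\lesssim n^{\gamma'-\gamma}\big(|u-r|^{2\gamma'-1}+|u-r|^{2\gamma-1}\big).
\]
Hence $\|c^n(u,\cdot)-c(u,\cdot)\|_{L^2[0,T]}\to0$ uniformly in $u$ and $y$. In particular, $\Gamma^n_t\to\Gamma_t$ in Hilbert--Schmidt norm, uniformly in $t$ and $y$. The resolvents have norm at most one, so they also converge uniformly.

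By (F1), $\|\chi_t(u)\|_\psi$ is bounded and $\|\chi^n_t(u)-\chi_t(u)\|_\psi\to0$, uniformly in $u\le t$. Moreover,
\[
|\phi_t|\lesssim|\chi_t(t)|+\|\chi_t\|_{L^2[0,t]}.
\]
It follows that $\phi$ is sub-Gaussian and that $\phi^n\to\phi$ in $L^2(dt\,d\W)$. By (F2), $\Lambda$ has mean one. The densities $\Lambda^n$ converge to $\Lambda>0$ in probability, and therefore in $L^1$ by Scheff\'e's lemma. \qed

\subsection{Proof of Theorem \ref{thm:feedback}}\label{app:feedback}

\emph{Existence.} A bounded drift can be added by Girsanov's theorem, so let $\mu=0$. Start from a Brownian motion $(Y,W)$, put $h^n_t=\int_0^t\kappa_n(t,s,Y)\,dW_s$, and change the measure by $\mathcal E(\int h^n\cdot dY)$. With $B=Y-\int h^ndt$, this gives a solution of \eqref{eq:feedback} for the kernel $\kappa_n$. Let $\P^n$ be the law of $(Y,B,W)$.

By Proposition \ref{prop:lik}, the $Y$-marginals converge to $\Lambda\W$ in total variation. The sequence $\P^n$ is therefore tight; let $\P$ be a limit point. Independence of increments passes to weak limits, so $(B,W)$ is a Brownian motion under $\P$ for the canonical filtration.

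Fix $t$ and $\varepsilon>0$. Choose a bounded non-anticipative step functional $f(s,y)$, continuous in $y$, such that
\[
\int\!\!\int_0^t|\bar\kappa(t,s,y)-f(s,y)|^2\,ds\;\Lambda\,d\W\le\varepsilon .
\]
The functions $\bar\kappa_n$ are uniformly bounded and converge uniformly to $\bar\kappa$. By It\^o's isometry and convergence in total variation,
\[
\limsup_n\E^{n}\Big|Y_t-B_t-\int_0^tf(s,Y)\,dW_s\Big|^2\le\varepsilon .
\]
The integrand is a non-negative continuous function of $(Y,B,W)$, so the same bound holds under $\P$. Hence the two sides of \eqref{eq:feedback} differ by at most $2\sqrt\varepsilon$ in $L^2(\P)$. As $\varepsilon$ is arbitrary, $\P$ is a solution.

\emph{Uniqueness, Step 1: an estimate.} Take any weak solution, and carry out the reduction in the proof of Theorem \ref{thm:girsanov}. The index $n_0$ can be chosen in terms of $\kappa$ alone. After the reduction, $Y=B+Z^k$ with $k(t,s)=\kappa'(t,s,Y)$ and $\kappa'=\kappa-\kappa_{n_0}$. Let $Y^n,h^n,V^n$ correspond to $k_n$ as in Section \ref{sec:adapted}.

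For $\R^{d\times m}$-valued $\ell(t,s)$ with the measurability of a kernel, put
\[
I_n(\ell)=\int_0^T\Big(\int_0^t\ell(t,s)\,ds\Big)^{\!\top}dY^n_t,\qquad \|\ell\|_*^2=\E\iint_{s<t}(t-s)^{1/2}|\ell(t,s)|^2\,ds\,dt .
\]
We claim that, uniformly in $n$,
\begin{equation}\label{eq:star}
\E|I_n(\ell)|\lesssim\|\ell\|_* .
\end{equation}
By truncation it suffices to treat bounded $\ell$. The integral against $dB$ satisfies \eqref{eq:star}, because
\[
\Big|\int_0^t\ell(t,s)\,ds\Big|^2\lesssim\int_0^t(t-s)^{1/2}|\ell(t,s)|^2ds .
\]
With $h^n_t(s)=\int_0^sk_n(t,r)\,dW_r$, the integral against $h^n_t\,dt$ equals
\[
\iint_{s<t}\ell(t,s)^\top h^n_t(s)\,ds\,dt+\int_0^T\!\int_s^T\Big(\int_r^T\ell(t,s)^\top k_n(t,r)\,dt\Big)dW_r\,ds .
\]
For the first term, use Cauchy--Schwarz, the bound $\E|h^n_t(s)|^2\lesssim(t-s)^{2\gamma-1}$, and the integrability of $(t-s)^{2\gamma-3/2}$.

For the second term, note that $\int_r^\infty(t-s)^{-1/2}(t-r)^{\gamma-1}dt\lesssim(r-s)^{\gamma-1/2}$. By Cauchy--Schwarz,
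\[
\Big|\int_r^T\ell(t,s)^\top k_n(t,r)\,dt\Big|^2\lesssim(r-s)^{\gamma-1/2}\int_r^T(t-s)^{1/2}|\ell(t,s)|^2(t-r)^{\gamma-1}dt .
\]
Integrate over $r$, using
\[
\int_s^t(r-s)^{\gamma-1/2}(t-r)^{\gamma-1}dr\lesssim(t-s)^{2\gamma-1/2}\lesssim1 .
\]
It\^o's isometry then completes the proof of \eqref{eq:star}.

\emph{Step 2: the law of $(Y,W)$ under $\hat\P$.} Suppose that $\ell$ is predictable for the filtration of $Y$ and that $\|\ell\|_*<\infty$. Let $I(\ell)$ be the It\^o integral of $(\int_0^t\ell(t,s)\,ds)^\top$ against the $\hat\P$-Brownian motion $Y$, taken in that filtration.

For elementary $\ell$, we have $I_n(\ell)\to I(\ell)$ in probability, since $Y^n\to Y$. Such $\ell$ are dense for $\|\cdot\|_*$. The map $\ell\mapsto I(\ell)$ is continuous from $\|\cdot\|_*$ to convergence in probability, because $\hat\P\sim\P$. By \eqref{eq:star}, $I_n(\ell)\to I(\ell)$ in probability for every such $\ell$.

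Fix $\tau\le T$. By stochastic Fubini, $W_\tau-V^n_\tau=I_n(k_n\one_{\{s\le\tau\}})$. Since $4\gamma>1$, we have $\|k\|_*<\infty$ and $\|k_n-k\|_*\to0$. Hence $V^n_\tau\to W_\tau-\Theta_\tau(Y)$ in probability, where
\[
\Theta_\tau(y)=\int_0^T\Big(\int_0^{t\wedge\tau}\kappa'(t,s,y)\,ds\Big)^{\!\top}dy_t
\]
is an It\^o integral on Wiener space. Now pass to the limit in Proposition \ref{prop:two}, using $e^{-U_n}\to e^{-U}$ in $L^1$. Under $\hat\P$, the pair $(Y,W)$ has the finite-dimensional distributions of $(y,v+\Theta(y))$ under $\W(dy)\otimes\W'(dv)$. This law does not depend on the solution we started from.

\emph{Step 3: conclusion.} Let $\P_1$ and $\P_2$ be the laws of $(Y,B,W)$ for two weak solutions. Then $\P_1$, $\P_2$ and $\P_3=(\P_1+\P_2)/2$ are all weak solutions on the canonical space. By \eqref{eq:feedback}, $B$ is $\P_3$-almost surely a function of $(Y,W)$.

Let $L>0$ be the density $d\hat\P_3/d\P_3$ constructed in Theorem \ref{thm:girsanov}. It is built from stochastic integrals and limits in probability, and $\P_i\ll\P_3$. So $L$ is also a version of $d\hat\P_i/d\P_i$ for $i=1,2$. By Step 2, the measures $L\P_1$ and $L\P_2$ agree on $\sigma(Y,W)$, and hence everywhere. Dividing by $L$ gives $\P_1=\P_2$. Equivalence to $\W$ follows from Theorem \ref{thm:girsanov}. \qed

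\section{Applications: proofs}

\subsection{Proof of Lemma \ref{lem:young}}\label{app:young}

Decrease $\beta$ slightly, so that the H\"older norm of $\rho$ on $[0,t]$ is continuous in $t$. By localization, we may assume that this norm is bounded.

For $j\ge0$, let $\delta_j=T2^{-j}$ and $K_j=K\one_{(\delta_{j+1},\delta_j]}$. Set
\[
\zeta_j(t)=\int_0^tK_j(t-s)\,dW_s,\qquad \bar\zeta(t)=\int_{-\infty}^0K(t-s)\,dW_s .
\]
We have $\E|\bar\zeta(t)|^2\lesssim t^{2\gamma-1}$, which is integrable. By Remark \ref{rem:basic}, $\int_0^\cdot(\bar\zeta+\sum_{j\le J}\zeta_j)\,dt\to B^H$ in probability in every H\"older norm of order less than $H$. The corresponding Young integrals of $\rho$ therefore converge to $\int\rho\,dB^H$.

Let $t_j=(t-\delta_j)_+$. The function $K_j(t-s)$ vanishes for $0\le s<t_j$, so $\rho_{t_j}$ may be moved inside the integral defining $\zeta_j(t)$. This gives
\[
\rho_t\zeta_j(t)=\int_0^tK_j(t-s)\rho_s\,dW_s+r_j(t),
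\]
where
\[
r_j(t)=(\rho_t-\rho_{t_j})\zeta_j(t)+\int_{t_j}^tK_j(t-s)(\rho_{t_j}-\rho_s)\,dW_s .
\]
Both terms of $r_j(t)$ have $L^2$-norm $\lesssim\delta_j^{\beta+\gamma-1/2}=\delta_j^{\beta+H-1}$, which is summable in $j$. Put $r=\rho\bar\zeta+\sum_jr_j$, integrate in $t$, and let $J\to\infty$. By Remark \ref{rem:basic}, the remaining terms converge to $Z^k$ with $k(t,s)=K(t-s)\rho_s$. \qed

\subsection{Proof of Theorem \ref{thm:mixed}(i)}\label{app:mixed}

Let $\kappa(t,s)=K(t-s)I_m$ for $-\infty<s<t$. The corresponding $c$ is the covariance density of fBm stated in the theorem. Let
\[
Z^n_t=\int_0^t\int_{-\infty}^u\kappa_n(u,s)\,dW_s\,du ,
\]
and let $X^n$ solve \eqref{eq:mixed} with $Z^n$ in place of $B^H$. This is a Lipschitz equation driven by continuous semimartingales, so it has a unique solution.

\emph{The law of $X^n$.} Put $Y^n=B+\int\alpha(X^n)\,dZ^n$, so that
\[
dX^n=b(X^n)\,dt+\sigma(X^n)\,dY^n .
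\]
By (F2), $Y^n$ is an $(\F_t)$-Brownian motion under an equivalent measure. Hence $X^n=\Psi(Y^n)$, and $Y^n$ satisfies the equation in Proposition \ref{prop:lik}. It follows that $\Law(X^n)\to(\Lambda\W)\circ\Psi^{-1}$ in total variation. In particular, the H\"older norms of $X^n$ of any order less than $1/2$ are bounded in probability. It remains to show that $X^n\to X$ uniformly in probability.

\emph{Convergence.} Fix $H'\in(1/2,H)$, $\beta\in(1-H',1/2)$ and $p\ge2$ with $1/p<1/2-\beta$. As in Remark \ref{rem:basic}, $Z^n\to B^H$ in probability in the $H'$-H\"older norm. Given $R>|x_0|$ and $\varepsilon>0$, let $\tau$ be the first time $t\le T$ at which one of the following occurs on $[0,t]$, or $T$ if none does:
\begin{itemize}
\item the $\beta$-H\"older norm of $X$ or $X^n$, or the $H'$-H\"older norm of $B^H$, reaches $R$;
\item the $H'$-H\"older norm of $B^H-Z^n$ reaches $\varepsilon$.
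\end{itemize}
These norms are continuous in $t$, because all paths are H\"older continuous of a higher order.

Put $D=(X-X^n)_{\cdot\wedge\tau}$. On an interval $I=[t_0,t_0+\delta]$ with $\delta\le1$, let $[D]_I$ be the $\beta$-H\"older seminorm. The variable $N_I=|D_{t_0}|+[D]_I$ is bounded. Since $\rho$ has a bounded Lipschitz derivative, the $\beta$-H\"older norm of $\rho(X)-\rho(X^n)$ on $I\cap[0,\tau]$ is at most $C_RN_I$. We bound the contributions to $[D]_I$ as follows.
\begin{itemize}
\item By Young's inequality, $\int(\rho(X)-\rho(X^n))\,dB^H$ contributes at most $C_R\delta^{H'-\beta}N_I$, and $\int\rho(X^n)\,d(B^H-Z^n)$ at most $C_R\varepsilon$.
\item The drift contributes at most $C\delta^{1-\beta}N_I$.
\item By the Burkholder--Davis--Gundy inequality and Kolmogorov's criterion, the contribution of the It\^o integral has $L^p$-norm at most $C\delta^{1/2-\beta}\|N_I\|_{L^p}$.
\end{itemize}
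Thus
\[
\|[D]_I\|_{L^p}\le C_R\,\delta^{1/2-\beta}\|N_I\|_{L^p}+C_R\,\varepsilon .
\]
Choose $\delta$, depending on $R$, so that $C_R\delta^{1/2-\beta}\le1/2$, and iterate over consecutive intervals. This gives $\|\sup_t|D_t|\|_{L^p}\le C'_R\,\varepsilon$ for all $n$.

Finally, $\limsup_n\P(\tau<T)$ is bounded by a quantity that does not depend on $\varepsilon$ and tends to zero as $R\to\infty$. Letting $n\to\infty$, then $\varepsilon\to0$, and then $R\to\infty$ proves the convergence. \qed

\subsection{Proof of Theorem \ref{thm:additive}}\label{app:additive}

Let $H<1/2$. For a continuous path $x$ with supremum norm one,
\[
|\mathsf J_\gamma x(t)|\lesssim t^\gamma,\qquad |\mathsf I\mathsf J_\gamma x(t)|\lesssim t^{2\gamma},\qquad |\mathcal Tx(t)|\lesssim t^\gamma .
\]
So $\mathcal T$ is a bounded causal operator. It is injective on every interval $[0,t]$, because $\mathsf J_{\gamma}$ and $\mathsf J_{-\gamma}$ invert each other on these paths and the Abel operator $\mathsf I$ is injective. By the Lusin--Souslin theorem, $\mathcal T$ is a Borel isomorphism onto its range. It therefore preserves and reflects absolute continuity and singularity.

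For bounded predictable $b$ and $\theta$, integration by parts and Fubini's theorem give
\begin{equation}\label{eq:T}
\mathcal T\Big(\int_0^\cdot b_s\,ds+\int_0^\cdot\theta_s\,dW_s\Big)(t)=\int_0^t\!\int_0^uk_0(u,s)\,b_s\,ds\,du+Z^{k_0\theta}_t,
\end{equation}
where
\[
k_0(t,s)=b_H\,(s/t)^\gamma(t-s)^{\gamma-1}
\]
and $(k_0\theta)(t,s)=k_0(t,s)\theta_s$. Note that $\gamma>1/4$ exactly when $H<1/4$.

\emph{Part (i).} Equivalence for bounded $\theta$ follows from \eqref{eq:T} and Theorem \ref{thm:girsanov}. Next,
\[
0\le b_H(t-s)^{\gamma-1}-k_0(t,s)\le b_H(t-s)^\gamma/t ,
\]
and the right-hand side is square-integrable on $\{0<s<t<T\}$. After localizing $\theta$, we see that $Z^{k_0\theta}_t$ differs from $(b_H/\gamma)\int_0^t(t-s)^\gamma\theta_s\,dW_s$ by the integral of a predictable drift of almost surely finite energy. Theorem \ref{thm:dichotomy} now gives the remaining claims. It also gives singularity when $H\ge1/4$ and $\theta\equiv1$.

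\emph{Part (ii).} The map $(t,x_{\cdot\wedge t})\mapsto(t,(\mathcal Tx)_{\cdot\wedge t})$ is continuous and injective on the Polish space of stopped paths. By the Lusin--Souslin theorem, there are bounded non-anticipative $\tilde b$ and $\tilde\sigma$ such that
\[
\tilde b(t,\mathcal Tx)=b(t,x_0+x),\qquad \tilde\sigma(t,\mathcal Tx)=\sigma(t,x_0+x).
\]
Put $\kappa(t,s,y)=k_0(t,s)\tilde\sigma(s,y)$ and $\mu(t,y)=\int_0^tk_0(t,s)\tilde b(s,y)\,ds$.

If $X$ solves \eqref{eq:additive}, then by \eqref{eq:T} the process $Y=\mathcal T(X-x_0)$ solves \eqref{eq:feedback} with $B=\mathcal TB^H$. Conversely, let $Y$ solve \eqref{eq:feedback}. The range of $\mathcal T$ has full Wiener measure, so $B^H=\mathcal T^{-1}B$ is a well-defined adapted fBm. The process
\[
X=x_0+\int\tilde b(s,Y)\,ds+\int\tilde\sigma(s,Y)\,dW_s+B^H
\]
satisfies $\mathcal T(X-x_0)=Y$, and hence solves \eqref{eq:additive}. The claim now follows from Theorem \ref{thm:feedback}.

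\emph{Part (iii).} For $H\ge1/4$, the laws of $B^H$ and $B^H+W$ are singular on every interval $[0,T/l]$, $l\ge1$. For $H<1/2$ this was shown in part (i). For $H\ge1/2$ the two processes have different quadratic variations.

Choose Borel sets $A_l$, determined by the path on $[0,T/l]$, such that $B^H\notin A_l$ and $B^H+W\in A_l$ almost surely. The set $A=\liminf_lA_l$ has the same two properties. It is determined by the path on $[0,t]$ for every $t>0$. So $\one_A(x)\one_{\{t>0\}}$ and $\one_{A^c}(x)\one_{\{t>0\}}$ are non-anticipative.

With the first of these as $\sigma$, both $B^H$ and $B^H+W$ solve \eqref{eq:additive}, and their laws differ. With the second, any solution would satisfy
\[
X=B^H+\one_{\{X\notin A\}}W .
\]
On $\{X\in A\}$ this gives $X=B^H\notin A$, and on $\{X\notin A\}$ it gives $X=B^H+W\in A$. Both events would be null, which is impossible. \qed

\end{document}
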